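\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[A two-valued minimal graph of exponential growth]
{An entire two-valued minimal graph\\ of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
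We construct an entire two-valued minimal graph over $\bR^9$ whose height over the disc of radius $R$ lies between $\exp(cR^3)$ and $\exp(CR^3)$. Hence the polynomial growth conjecture for entire minimal graphs is false for two-valued graphs, in every dimension $n\geq 9$. The graph has branch points, and its blowdown cone is a sum of two cylinders over Simons cones. It solves a thin obstacle problem for two minimal membranes. The force between the membranes resonates with the positive Jacobi field of the Simons cone, and as a result the level sets of one membrane recede at a logarithmic rate.
\end{abstract}

\maketitle

\section*{Introduction}

An entire solution of the minimal surface equation on $\bR^n$ is affine when $n\leq 7$. This is the theorem of Bernstein, as extended by Fleming, De Giorgi, Almgren and Simons; see \cite{Giusti}. Bombieri--De Giorgi--Giusti \cite{BDGG} found a solution of cubic growth on $\bR^8$, and Simon \cite{Simon} constructed many others. Past the critical dimension the basic question is how fast such a solution can grow. A long-standing conjecture, which goes back to Bombieri--Giusti \cite{BG}, predicts that the growth is always polynomial; see also \cite{Guo}. Simon \cite{Simon} confirmed this under hypotheses on the cone at infinity.

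Hiesmayr \cite{Hie} took up the Bernstein problem for two-valued minimal graphs, which model stable minimal hypersurfaces near branch points of multiplicity two. He proved that an entire two-valued minimal graph over $\bR^3$ is a pair of planes, and that the same holds in all dimensions under a linear growth bound. He also extended the classical area and gradient estimates to this class. This leaves open what entire two-valued graphs look like once rigidity fails, and whether branching produces anything beyond unions of two classical solutions. The branched graphs of Simon--Wickramasekera \cite{SW07}, Krummel \cite{Kru} and Franceschini--Mazzeo--Minter \cite{FMM} are defined over discs or cylinders, and are not entire.

Our main result shows that branching changes the behaviour at infinity drastically.

\begin{introthm}\label{thm:main}
Let $n\geq 9$. There is a two-valued function $u\in C^{1,1/2}_{\mathrm{loc}}(\bR^n;\calA_2)$ whose graph is minimal, and for which there are $0<c<C$ with
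\[
\exp(cR^3)\leq \sup_{D_R}\norm{u}\leq \exp(CR^3)\quad\text{for all large }R.
\]
The graph has branch points, and its blowdown cone is a sum of two cylinders over Simons cones.
\end{introthm}

Thus the polynomial growth conjecture fails for two-valued graphs. To our knowledge this is the first entire minimal graph of codimension one in Euclidean space, with finitely many sheets, that grows faster than every polynomial. We know of no earlier entire two-valued minimal graph with branch points either. Branching is essential to the construction. We do not settle the conjecture for single-valued graphs, and we make no claim about two-valued graphs with $n\leq 8$.

The source of branched graphs is the following existence theorem, in which the branch set is not prescribed; see Proposition~\ref{prop:dirichlet}. Write $\Pi=\{x_0=0\}$ for a coordinate hyperplane in $\bR^n$, and call a function \emph{even} if it is invariant under reflection in $\Pi$.

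\begin{introthm}\label{thm:dir}
Let $\varphi_1,\varphi_2\in C^0(\partial D_R)$ be even, with $\varphi_1>\varphi_2$ on $\Pi\cap\partial D_R$. There is a two-valued minimal graph $\{u_1,u_2\}$ over $D_R$, with boundary values $\{\varphi_1,\varphi_2\}$, so that $u_1,u_2$ are even and $u_1\geq u_2$ on $\Pi$.
\end{introthm}

The two sheets are membranes that may cross freely, except over $\Pi$. The link between thin obstacles and two-valued graphs of the form $\{u,-u\}$ is due to Focardi--Spadaro \cite{FS}. Thin two-membrane problems in dimension two were studied by Ferreri--Spolaor--Velichkov \cite{FSV}.

Let us explain where the exponential comes from. We place two Simons cylinders in $\bR^{10}$ so that they are ordered over $\Pi$, and touch along a set of codimension three. The second sheet behaves like the graph of \cite{BDGG}. The first sheet, left to itself, would be vertical. At distance $\rho$ from the origin and at height $-\rho$, the second sheet is displaced from its cylinder by about $\rho^{-1}$. It therefore presses on the first sheet along a tube of width about one. This tube has relative capacity $\rho^{-1}$, so that the first sheet is displaced by about $\rho^{-2}$. This is exactly the decay rate of the positive Jacobi field on the Simons cone. Every dyadic scale thus makes the same contribution, and the level set of $u_1$ at height $z$ lies at distance about $(\log z)^{1/3}$ from the origin.

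Several tools are adapted from earlier work. The defining functions that we use for the Simons cone come from \cite{BDGG,DPP}. Barriers that prevent concentration near the spine of a cylindrical cone were introduced by Sz\'ekelyhidi \cite{Sze} and Edelen--Sz\'ekelyhidi \cite{ES}; see also Wang \cite{Wang}. Linearising in the viscosity sense is the method of Savin \cite{Savin}.

\subsection*{Overview}
In Section~\ref{sec:membrane} we solve the two-membrane problem in a disc. Section~\ref{sec:barriers} contains the barriers near the Simons cylinder. In Section~\ref{sec:trap} we use them to trap both sheets at all scales, for suitably chosen data on a large disc. In Section~\ref{sec:growth} we estimate the force between the sheets and prove Theorem~\ref{thm:main}.

\section{The thin two-membrane problem}\label{sec:membrane}

\subsection{Notation and known results}
We write $\calA_2$ for the unordered pairs of real numbers, and $\norm{\{a,b\}}=\abs a+\abs b$. Discs in $\bR^n$ are denoted $D_R$, and points of $\bR^{n+1}$ are written $X=(x,z)$. A $C^{1,\alpha}$ two-valued function is a \emph{two-valued minimal graph} if its graph is a stationary varifold. A \emph{branch point} is a point near which it is not given by two $C^1$ functions. We call an integral $n$-varifold in $\bR^{n+1}$ \emph{admissible} if it is stationary, has stable regular part, and has no classical singularity of density $3/2$.

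\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}[label=(\alph*),font=\upshape]
\item \textup{\cite[Prop.~3.1, Lem.~4.1]{Hie}} A two-valued minimal graph over $D_2$ has area at most $C(n)$ in unit balls centred over the origin, and $\sup_{D_1}\norm{Du}\leq C\exp(C\sup_{D_2}\norm u)$.
\item \textup{\cite[Thm.~5.2]{Hie}, \cite{SW16}} A locally Lipschitz two-valued function with stationary graph is of class $C^{1,1/2}_{\mathrm{loc}}$.
\item \textup{\cite[Thm.~A and Part~2]{MW}} Let $V$ be admissible in a ball, and let $P\neq P'$ be hyperplanes through the centre. If $V$ is close enough to $2\abs P$, then in a smaller ball it is the graph over $P$ of a two-valued function with small Lipschitz constant. If $V$ is close enough to $\abs P+\abs{P'}$, then in a smaller ball it consists of four $C^{1,\alpha}$ hypersurfaces with a common boundary, whose tangent planes are close to $P$ or $P'$.
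\end{enumerate}
\end{thm}

\subsection{Existence and regularity}
Given functions $u_1,u_2$ we put
\[
E_i^-=\{z\leq u_i(x)\},\quad E_i^+=\{z\geq u_i(x)\},\quad
\calT=\{(x,z)\mid x\in\Pi,\ z=u_1(x)=u_2(x)\}.
\]
We call $\calT$ the \emph{contact set}.

\begin{prop}\label{prop:dirichlet}
Let $\Omega=D_R$, and let $\varphi_1,\varphi_2$ be as in Theorem~\ref{thm:dir}. There are even functions $u_1,u_2\in C^0(\overline\Omega)$ with these boundary values, locally Lipschitz in $\Omega$ and depending continuously on the data in the uniform norm, so that the following hold.
\begin{enumerate}[label=(\roman*),font=\upshape]
\item $u_1\geq u_2$ on $\Pi$, and $\{u_1,u_2\}$ is a two-valued minimal graph whose varifold is admissible.
\item $u_1$ is a supersolution and $u_2$ a subsolution of the minimal surface equation. Both are solutions away from $\Pi\cap\{u_1=u_2\}$.
\item Let $U\subset\Omega\times\bR$ be open. If $E_2^-$ misses $U\cap(\Pi\times\bR)$, then $E_1^-$ minimises perimeter in $U$. If $E_1^+$ misses $U\cap(\Pi\times\bR)$, then $E_2^-$ does.
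\end{enumerate}
\end{prop}

\begin{proof}
\emph{The minimiser.} For even $v_1,v_2\in BV(\Omega)$ set
\[
J(v_1,v_2)=\sum_{i=1}^2\Big(\int_\Omega\sqrt{1+\abs{Dv_i}^2}+\int_{\partial\Omega}\abs{v_i-\varphi_i}\Big)+2\int_{\Pi\cap\Omega}(v_2-v_1)_+ .
\]
The last integrand is $1$-Lipschitz in each trace. The trace inequality on $\Omega\cap\{x_0>0\}$ thus shows that $J$ is lower semicontinuous, just as for the term on $\partial\Omega$ in \cite[Ch.~14]{Giusti}. Let $(u_1,u_2)$ be a minimiser; by truncation we may take it bounded by $\max_i\sup\abs{\varphi_i}$. Both functions are smooth solutions away from $\Pi$.

Raising $u_1$ or lowering $u_2$ does not increase the last term of $J$. So $u_1$ is a supersolution and $u_2$ a subsolution. Moreover $u_1\geq\bar u_1$ and $u_2\leq\bar u_2$, where $\bar u_i$ solves the usual Dirichlet problem with data $\varphi_i$. In particular $u_1>u_2$ in a fixed neighbourhood of $\Pi\cap\partial\Omega$. Hence each $u_i$ minimises area near $\partial\Omega$, and attains its data continuously. Strict convexity now gives uniqueness. Taking maxima and minima of two minimisers shows that ordered data have ordered minimisers. After adding constants we find that the minimiser is a $1$-Lipschitz function of the data in the uniform norm.

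\emph{The varifold.} Let $W\subset\Pi\times\bR$ be the wall where the trace of $E_2^-$ is not contained in that of $E_1^-$, and let $V=\abs{\partial E_1^-}+\abs{\partial E_2^-}+2\abs W$. Vertical rearrangement \cite[Ch.~14]{Giusti} increases neither the perimeters nor the area of the wall. Hence $(E_1^-,E_2^-)$ minimises the mass of $V$ among all pairs of even sets. Thus $V$ is stationary under deformations that commute with the reflection. As $V$ is symmetric, it is stationary. This minimality also gives (iii): reflect each half of a competitor, and note that no wall is created.

Modulo two $V$ is a boundary, so it has no classical singularity of density $3/2$. Let $\Sigma$ be a component of $\reg V$. If $\Sigma$ is tangent to $\Pi\times\bR$ at one of its points in this hyperplane, then by symmetry and analyticity it is flat. Otherwise $\Sigma$ meets $\Pi\times\bR$ only orthogonally. The vertical component $\nu_z$ of a local unit normal is then even, and non-zero away from $\Pi\times\bR$. By the strong maximum principle $\abs{\nu_z}$ is a positive Jacobi field on $\Sigma$. In both cases $\Sigma$ is stable. So $V$ is admissible.

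\emph{Regularity.} Replace $\varphi_2$ by $\varphi_2-t$, where $t\geq0$, and write $V_t$ for the resulting varifold. Call $t$ \emph{good} if the minimiser is locally Lipschitz and has $u_1\geq u_2$ on $\Pi$. Large $t$ are good, as the minimiser is then $(\bar u_1,\bar u_2-t)$. For good $t$ the varifold $V_t$ is a two-valued minimal graph, by Theorem~\ref{thm:known}(b). The gradient estimate shows that the set of good $t$ is closed.

It is also open. Indeed, if $t$ is good then every tangent cone of $V_t$ is a non-vertical plane, or a sum of two such planes. Moreover $V_{t'}\to V_t$ as $t'\to t$, because the convergence is smooth away from $\Pi\times\bR$ and an integral limit cannot charge a null set. Apply Allard's theorem or Theorem~\ref{thm:known}(c) in finitely many balls, which cover the part of $V_t$ over $\Pi$ outside the fixed neighbourhood above. For $t'$ near $t$ the tangent planes of $V_{t'}$ in these balls are uniformly non-vertical. Hence there is no wall, the gradients are locally bounded, and $t'$ is good. Therefore $t=0$ is good, which proves (i) and the rest of (ii).
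\end{proof}

\subsection{Mean-concave sets}
Where $\nabla\Phi\neq0$ we write
\[
\calM\Phi=\Delta\Phi-\nabla^2\Phi(\nu,\nu),\qquad \nu=\nabla\Phi/\abs{\nabla\Phi}.
\]
A closed set $S$ is \emph{mean-concave} in an open set $U$ if $\calM\Phi(p)\geq0$ whenever $\Phi\in C^2$ has a local minimum on $S$ at a point $p\in S\cap U$ with $\nabla\Phi(p)\neq0$. This property is preserved by finite unions and by local Hausdorff limits. By Proposition~\ref{prop:dirichlet}(ii), the sets $E_1^+$ and $E_2^-$ are mean-concave in $\Omega\times\bR$, while $E_1^-$ and $E_2^+$ are mean-concave away from $\calT$.

We call $\Phi$ a \emph{barrier at $p$} if $\Phi(p)=0$, $\nabla\Phi(p)\neq0$ and $\calM\Phi(p)<0$. A mean-concave set contained in $\{\Phi\geq0\}$ cannot contain such a point.

\section{Barriers near the Simons cylinder}\label{sec:barriers}

\subsection{The linearised operator}
Write the points of $\bR^{10}$ as $X=(\xi,\eta)$, with $\xi=(\xi',\xi'')\in\bR^4\times\bR^4$ and $\eta=(w,z)\in\bR^2$, and let $x=(\xi,w)$. Put
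\[
r=\abs\xi,\qquad q=\abs{\xi'}^2-\abs{\xi''}^2,\qquad\theta=q/r^2,\qquad F=qr .
\]
Then $\abs F\leq r^3$, and $\bC=\{F=0\}$ is the cylinder over the Simons cone. Exchanging $\xi'$ and $\xi''$ replaces $F$ by $-F$, so all that follows applies to $-F$ too. Bounds that involve negative powers of $r$ are void on the spine $\{r=0\}$. We use the cylinders
\[
Q_\rho=\{r\leq\rho,\ \abs\eta\leq\rho\},\qquad Z_\rho(\zeta)=\{\abs x<\rho,\ \abs{z-\zeta}<\rho\},\qquad Z_\rho=Z_\rho(0).
\]
A \emph{centre of size $H$} at scale $\rho$ is a harmonic function $h=h(\eta)$ with $\abs h+\rho\abs{\nabla h}+\rho^2\abs{\nabla^2h}\leq H$ on the region considered.

We have $\abs{\nabla(qr^k)}^2=r^{2k+2}(4+k(k+4)\theta^2)$ and $\Delta(qr^k)=k(k+10)r^k\theta$, from which
\begin{equation}\label{eq:cap}
\calM(qr^k)=r^k\theta\Big(7k-2-\frac{4k(k+4)(1-\theta^2)}{4+k(k+4)\theta^2}\Big).
\end{equation}
The bracket is strictly increasing in $\theta^2$, and equals $(k-1)(2-k)$ at $\theta=0$. Hence $\calM(qr^k)$ has the sign of $q$ when $1\leq k\leq2$. Moreover $\calM F=O(\abs F^3r^{-8})$. With $N=\nabla q/\abs{\nabla q}$ define
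\[
\calL\gamma=\Delta\gamma-\nabla^2\gamma(N,N)-4r^{-1}\partial_r\gamma .
\]
Let $\eps=\abs F r^{-3}+\abs{\nabla\gamma}r^{-2}$. Where $\eps$ is small, expanding the unit normal of $F+\gamma$ around that of $F$ gives
\begin{equation}\label{eq:expand}
\calM(F+\gamma)=\calL\gamma+O\big(\abs F^3r^{-8}\big)+O\big(\eps(\abs{\nabla^2\gamma}+r^{-1}\abs{\nabla\gamma})\big).
\end{equation}
The first-order term in $\calL$ comes from $\nabla\log\abs{\nabla F}=2r^{-1}\partial_r+O(\abs\theta/r)$.

On $\bC$ the operator is intrinsic. It equals $\calL_0+r^{-2}\Delta_{\mathrm{link}}$, where
\[
\calL_0=\partial_r^2+2r^{-1}\partial_r+\Delta_\eta
\]
is the Laplacian of $\bR^3\times\bR^2$ on functions that are radial in $\bR^3$. The equation $\calL f=0$ says that $r^{-2}f$ is a Jacobi field. For functions of $(r,\eta)$ we may replace $\calL$ by $\calL_0$ in \eqref{eq:expand}.

\begin{lem}\label{lem:limit}
Let $\rho_j\to\infty$ and $0<c\leq T_j\leq\rho_j$. Let $h_j$ be centres of size $O(\rho_j)$, and let $S_j$ be mean-concave in $\rho_jU$, where $U\subset\{r>0\}$ is open. Suppose that $(F-h_j)/T_j$ is bounded below on $S_j\cap\rho_jU'$, for every compact $U'\subset U$. For $X\in\bC\cap U$ let $f(X)$ be the least lower limit of $(F-h_j)(X_j)/T_j$, over points $X_j\in S_j$ with $X_j/\rho_j\to X$. Then $f$ is a lower semicontinuous viscosity supersolution of $\calL f=0$, possibly taking the value $+\infty$.
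\end{lem}

\begin{proof}
Suppose that $f-\phi$ has a strict local minimum at $X$, with $\phi$ smooth on $\bR^{10}$. Along a subsequence, $F-h_j-T_j\phi(\cdot/\rho_j)$ has local minima on $S_j$ at points $p_j$ with $p_j/\rho_j\to X$ and $F(p_j)=O(\rho_j)$. By \eqref{eq:expand}, $0\leq-T_j\rho_j^{-2}(\calL\phi(X)+o(1))+O(\rho_j^{-3})$.
\end{proof}

\subsection{A barrier near the spine}

\begin{lem}\label{lem:free}
There is $\Lambda\geq2$ with the following property. Let $h$ be a centre of size $H>0$ at scale $\rho$, and let $0\leq e\leq H$ and $M\geq\Lambda H^{5/4}$. Put
\[
\gamma=-h+4e+\big(M+e\rho^{-5/4}(\abs\eta^2-2r^2)\big)r^{-3/4}.
\]
Then $F+\gamma$ is a barrier at each of its zeros with $0<r\leq\rho$.
\end{lem}

\begin{proof}
Suppose that this fails at points $p$, along a sequence with $\Lambda\to\infty$. By scaling we may take $r(p)=1$. Let $g=(M+e\rho^{-5/4}\abs\eta^2)r^{-3/4}$. At $p$ the $2$-jet of $\gamma-g$ is $O(H)$, and $\abs{\nabla_\eta g}\lesssim\sqrt{eg}$, $\abs{\nabla_\eta^2g}\lesssim e$. Moreover $\Lambda H^{5/4}\leq g(p)\leq1+CH$. Hence $H\to0$, and we may assume that $g(p)\to g_\infty<\infty$.

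If $g_\infty>0$ then the $2$-jet of $F+\gamma$ converges to that of $r^{-3/4}(qr^{7/4}+g_\infty)$. This is a barrier by \eqref{eq:cap}. If $g_\infty=0$ then we use \eqref{eq:expand}. The errors are $O((g+H)^2)=o(g)$, whereas
\[
\calL_0\gamma=-\tfrac3{16}g+(4-\tfrac{45}8)e\rho^{-5/4}\leq-\tfrac3{16}g .
\]
Both cases are contradictory.
\end{proof}

\begin{cor}\label{cor:spine}
Let $h,H,e$ be as above. Suppose that $S$ is mean-concave in the interior of $Q_\rho$, and that $F\geq h-e(\rho/r)^{3/4}$ on $S\cap Q_\rho$. Then on $S\cap Q_\rho\cap\{\eta=0\}$,
\[
F\geq h-4e-\Lambda H^{5/4}r^{-3/4}\quad\text{and}\quad F\geq h-4e-\Lambda H^{7/6}r^{-1/2}.
\]
\end{cor}

\begin{proof}
The function $F+\gamma$ is positive on $S\cap\partial Q_\rho$ for all $M>0$, and on $S\cap Q_\rho$ for large $M$. Decrease $M$ to $\Lambda H^{5/4}$. By Lemma~\ref{lem:free} no zero can appear, which gives the first bound. The second follows from the first where $r^3\geq H$, and from $F-h\geq-2H$ elsewhere.
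\end{proof}

The next lemma carries information from the smooth part of $\bC$ to its spine.

\begin{lem}\label{lem:spread}
Let $\rho_j\to\infty$, $\inf T_j>0$ and $\abs{\tau_j}+T_j\leq\rho_j$. Let $S_j$ be mean-concave in the interior of $Q_{\rho_j}$, and let $B\subset Q_1\cap\{r>0\}$ be a ball centred on $\bC$. Suppose that
\[
F\geq\tau_j-o(T_j)(\rho_j/r)^{3/4}\ \text{ on }S_j\cap Q_{\rho_j},\qquad F\geq\tau_j+T_j\ \text{ on }S_j\cap\rho_jB .
\]
Then there are $c,C>0$ so that for large $j$,
\[
F\geq\tau_j+cT_j-C(\abs{\tau_j}+T_j)^{5/4}r^{-3/4}\quad\text{on }S_j\cap Q_{\rho_j/4}.
\]
If $\tau_j=0$, then $S_j$ also misses the ball of radius $cT_j^{1/3}$ around the origin.
\end{lem}

\begin{proof}
Lemma~\ref{lem:limit} gives a supersolution $f\geq0$ with $f\geq1$ on $B\cap\bC$. By the strong maximum principle, $f$ has a positive lower bound on $Q_{3/4}\cap\{r\geq1/4\}$. Compare $f$ in $Q_{3/4}$ with the subsolution $c'(r^2-\abs\eta^2+\frac12)-\delta r^{-1/2}$, and let $\delta\to0$. This gives $f\geq3c$ on $Q_{1/2}$, for some $c>0$. Distinguishing the cases $r\geq\delta\rho_j$ and $r\leq\delta\rho_j$, for arbitrary $\delta>0$, we find
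\[
F\geq\tau_j+2cT_j-o(T_j)(\rho_j/r)^{3/4}\quad\text{on }S_j\cap Q_{\rho_j/2}.
\]
The first conclusion follows from Corollary~\ref{cor:spine}, applied in translates of $Q_{\rho_j/4}$.

Suppose that the second fails. After rescaling by $T_j^{1/3}$, a subsequence converges to a mean-concave set in $\bR^{10}$ that contains the origin, and on which $F\geq c-Cr^{-3/4}$. The closure $S^*$ of its projection to $\bR^8$ has the same three properties. Hence $F>0$ on $S^*\cap\{r=b\}$ for some large $b$. Translate $S^*$ slightly, so that it meets $\{F<0\}$ while the translate of $S^*\cap\{r=b\}$ stays in $\{F>0\}$. The region $\{F<0\}$ is foliated by the dilates of a smooth, complete, non-compact minimal hypersurface \cite{BDGG,HS}. The deepest leaf that meets the translate of $S^*\cap\{r\leq b\}$ touches it away from the bounding sphere. By the strong maximum principle this set contains a piece of the leaf that reaches the sphere, which is absurd.
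\end{proof}

\subsection{A barrier near a set of codimension three}
Let $s^2=w^2+(\xi'_1)^2+(\xi''_1)^2$. Given $\rho,e\geq1$ put
\[
L=(e\rho)^{1/3},\qquad m=(\abs x^2+L^2)^{1/2},\qquad d=(s^2+L^3/m)^{1/2},
\]
so that $r,d\leq m$. Define $g_{\rho,e}=g_0+\kappa g_1+\kappa g_2+g_3$, where
\[
g_0=e\Big(\frac\rho m\Big)^{3/2},\quad g_1=g_0\Big(\frac mr\Big)^{1/2},\quad g_2=g_0\Big(\frac md\Big)^{1/2},\quad g_3=e^{-1/4}g_0\frac md .
\]
Here $\kappa>0$ is an absolute constant, fixed in the proof below. As $m\geq L$ and $md^2\geq L^3$, we have
\begin{equation}\label{eq:plateau}
g_0,g_2,g_3\leq e^{-1/2}L^3,\qquad\text{and}\qquad g_3\geq\tfrac12e^{1/4}\rho\ \text{ where }\abs xs^2\leq L^3 .
\end{equation}
For the second bound note that $md^2\leq3L^3$ there. We will need $g_3$ only for this bound. Relative to $e$ it becomes negligible as $e\to\infty$.

\begin{lem}\label{lem:pushed}
Fix $A>0$ and a family of functions $\chi\geq1$ that is bounded in $C^2(\bR^{10})$. There are $\Lambda,e_*,\delta>0$ with the following property. Let $h$ be a centre of size $H\leq A\rho$ at scale $\rho$, and suppose that
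\[
e_*\leq e\leq\rho^{3/2},\qquad e\rho^{1/2}\geq\Lambda H^{7/6}.
\]
Then $F-h+\chi(X/\rho)g_{\rho,e}$ is a barrier at each of its zeros with $\abs x\leq4\rho$ and $\min(r,s)\leq\delta\rho$. If $\chi\equiv1$, the last condition is unnecessary.
\end{lem}

\begin{proof}
Write $g=g_{\rho,e}$ and $\ell=\min(r,d)$. Then $\abs{\nabla^kg}\lesssim g/\ell^k$ for $k=1,2$. If $d\ll m$ then $L\ll m$ and $\abs w\ll m$, so that $r\geq m/2$. Hence
\[
\calN:=g_0/m^2+g_1/r^2+g_2/d^2\quad\text{is comparable to}\quad(g-g_3)/\ell^2 .
\]

We first estimate $\calL g$ where $\theta$ is small. On functions of $(r,w)$ the operator $\calL_0$ is the Laplacian of $\bR^4$. Therefore
\[
\calL g_0\leq-cg_0/m^2,\qquad\calL g_1\leq-cg_1/r^2+Cg_0/m^2 .
\]
Where $d\ll m$, the components of $N$ along the three coordinates in $s$ are $O(s/m)$. For $i=2,3$ we thus obtain $\calL g_i$, up to an error $O(g_i/m^2)$, by freezing $m$ and taking the Laplacian in these coordinates. In $\bR^3$ we have $\Delta d^{-1/2}\leq-\frac14d^{-5/2}$ and $\Delta d^{-1}\leq0$. Where $d\gtrsim m$ we simply have $\abs{\calL g_i}\lesssim g_i/m^2$. Thus
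\[
\calL g_2\leq-cg_2/d^2+Cg_0/m^2,\qquad\calL g_3\leq Cg_3/m^2\leq Ce^{-1/4}\calN .
\]
We fix $\kappa$ so small that $\calL g\leq-c\calN$ for large $e$.

Suppose now that the lemma fails, along a sequence with $\Lambda,e\to\infty$ and $\delta\to0$. Then $L=o(\rho)$. At the points in question
\begin{equation}\label{eq:capcond}
g_1\gtrsim\Lambda H^{7/6}r^{-1/2},\qquad F=h-\chi g .
\end{equation}
If $\chi\not\equiv1$ then $\ell=o(\rho)$. The terms in $\calL(\chi g)$ that contain derivatives of $\chi$ are then $O(g/\rho\ell)=o(\calN)$, where we use $g_3/\rho\ell\lesssim e^{-1/4}\calN$. We pass to a subsequence and distinguish two cases.

\emph{Case 1: $g\gtrsim r^3$.} Then $r/m\to0$ by \eqref{eq:plateau}, and $H=o(g)$ by \eqref{eq:capcond}. Consequently $g\lesssim r^3$. After rescaling by $r$, the $2$-jet of our function converges to that of $r^{-1/2}(qr^{3/2}+M)$ for some $M>0$. This is a barrier by \eqref{eq:cap}.

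\emph{Case 2: $g=o(r^3)$.} Then \eqref{eq:capcond} gives $H=o(r^3)$, and hence $H^2/r^3\leq H^{7/6}r^{-1/2}=o(g_1)$. The quantity $\eps$ in \eqref{eq:expand} is at most a constant times $\eps'=H/r^3+g/(\ell r^2)$, and the errors there are $O(\eps'g/\ell^2)+o(\calN)$. If $d\gtrsim m$, then $\eps'\to0$ and $g/\ell^2\lesssim\calN$. If $d/m\to0$, then \eqref{eq:plateau} and $H\leq AL^3/e$ give
\[
\eps'\lesssim\frac{e^{-1/2}L^3}{dm^2}\leq e^{-1/2}\frac dm,\qquad\text{whereas}\qquad\frac g{\ell^2}\lesssim\Big(\frac md\Big)^{1/2}\calN .
\]
Either way the errors are $o(\calN)$, and our function is a barrier.
\end{proof}

\begin{lem}\label{lem:linear}
Suppose that $\calL f=0$ and $\abs f\leq\abs x^{-1}(r^{-1/2}+s^{-1/2})$ on $\bC\cap Z_1\cap\{r,s>0\}$. Then $f$ extends smoothly to $\bC\cap Z_1\cap\{r>0\}$. Moreover there is $b$ with $\abs b\leq C$ and $\abs{f-b}\leq C\abs X$ in $Z_{1/2}$, where $C$ is an absolute constant.
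\end{lem}

\begin{proof}
The set $\{s=0\}$ has codimension three in $\bC$, so the singularity $s^{-1/2}$ is removable. Interior estimates then give $\abs f\lesssim\abs x^{-1}r^{-1/2}$ in $Z_{7/8}$.

Let $\bar f$ be the average of $f$ over the link, and let $\omega$ be the $L^2$-norm of $f-\bar f$ over the link. The first non-zero eigenvalue of the link is $6$. Hence $\calL_0\bar f=0$ and $\calL_0\omega\geq6\omega/r^2$. Regard both as functions on $\bR^3\times\bR^2$. The singularities are removable, first on $\{r=0,\,w\neq0\}$, which has codimension three, and then on $\{x=0\}$, which has codimension four. So $\bar f$ is harmonic and $\omega$ is subharmonic, and both are bounded in $Z_{3/4}$. Comparison with the supersolutions $C(r+\abs{\eta-\eta_0}^2)$ gives $\omega\lesssim r$. Interior estimates turn this into $\abs{f-\bar f}\lesssim r$. Take $b=\bar f(0)$.
\end{proof}

\section{Two sheets near two Simons cylinders}\label{sec:trap}

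\subsection{The configuration}
From now on $n=9$, and $x=(x_0,x_1,x_2,y,y')$ with $y,y'\in\bR^3$. We use the notation of Section~\ref{sec:barriers} in two ways, one for each sheet:
\begin{align*}
&\text{sheet }1: &\xi'&=(x_1,y), &\xi''&=(x_0,y'), &w&=x_2,\\
&\text{sheet }2: &\xi'&=(x_0,y), &\xi''&=(x_2,y'), &w&=x_1.
\end{align*}
This defines $r_i,q_i,F_i,\bC_i$. The index is dropped when the sheet is clear. In both cases $s^2=x_0^2+x_1^2+x_2^2$, and
\begin{equation}\label{eq:order}
q_1-q_2=s^2\quad\text{on }\Pi .
\end{equation}

\begin{lem}\label{lem:contact}
If $x\in\Pi$ has $F_1\leq T$ and $F_2\geq-T$, where $T>0$, then $\abs xs^2+\abs{F_1}+\abs{F_2}\leq CT$.
\end{lem}

\begin{proof}
Suppose first that $\max(\abs{x_1},\abs{x_2})\geq2\abs{(y,y')}$. Then $F_1\geq c\abs x^3$ or $F_2\leq-c\abs x^3$, and so $\abs x^3\leq CT$. Otherwise $r_1,r_2\geq\abs x/3$. Then $-3T/\abs x\leq q_2\leq q_1\leq3T/\abs x$, and we conclude by \eqref{eq:order}.
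\end{proof}

Let $R$ be large. The function
\[
h^R(w,z)=4R\arctan\big(z/(4R-w)\big)
\]
is harmonic, and is a centre of size $O(R)$ at scale $R$ on $\{\abs w\leq2R\}$. It serves as a bounded substitute for $z$. Consider a pair $(u_1,u_2)$ on $D_{2R}$ given by Proposition~\ref{prop:dirichlet}. Let $e_1,\Gamma$ be constants, to be chosen. For $\rho\leq R$ and $\zeta,a\in\bR$ we attach the following data to the two sheets:
\[
\begin{array}{c|ccccc}
&S&S'&F&h&e\\\hline
\text{sheet }1&E_1^+&E_1^-&-F_1&-a&e_1\\
\text{sheet }2&E_2^-&E_2^+&F_2&h^R-h^R(0,\zeta)&\Gamma\rho^{2/3}
\end{array}
\]
Thus $S$ is mean-concave, and $S'$ is mean-concave away from $\calT$. We say that the pair is \emph{trapped at scale $\rho$, with parameters $(\zeta,a)$,} if for both sheets
\begin{equation}\label{eq:trap}
F\geq h-e(\rho/r)^{1/2}\ \text{ on }S\cap Z_\rho(\zeta),\qquad F\leq h+g_{\rho,e}\ \text{ on }S'\cap Z_\rho(\zeta).
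\end{equation}
Suppose that this holds with $\abs a\leq\rho^{1/3}$, and that $\rho$ is large in terms of $e_1$. Since $\abs F\leq r^3$, the first inequality gives $F_1\leq\rho$ on $E_1^+$ and $F_2\geq-C(\Gamma)\rho$ on $E_2^-$. Lemma~\ref{lem:contact} yields
\begin{equation}\label{eq:zone}
\abs xs^2+\abs{F_1}+\abs{F_2}\leq C(\Gamma)\rho\quad\text{on }\calT\cap Z_\rho(\zeta).
\end{equation}

\subsection{Passing to a smaller scale}

\begin{prop}\label{prop:step}
There is $K\geq16$ so that the following holds if $\Gamma$, $e_1$ and $\rho_*$ are chosen large enough, in this order. Let $K\rho_*\leq\rho\leq R$, $\abs\zeta\leq R$ and $\abs a\leq\rho^{1/3}$. A pair that is trapped at scale $\rho$ with parameters $(\zeta,a)$ is trapped at scale $\rho'=\rho/K$ with parameters $(\zeta',a')$, where
\begin{equation}\label{eq:increments}
\abs{\zeta'-\zeta}\leq C\Gamma\rho^{2/3},\qquad\abs{a'-a}\leq Ce_1 .
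\end{equation}
\end{prop}

\begin{proof}
With $K$ and $\Gamma$ fixed, consider a sequence of trapped pairs with $e_1\to\infty$ and $\rho\geq e_1^{10}$. It suffices to prove the conclusion for the late terms of a subsequence. Translate by $-\zeta$ in the vertical direction, and consider either sheet. Let $e'$ be the value of $e$ at scale $\rho'$, so that $K^{-2/3}e\leq e'\leq e$. Note that $e\to\infty$.

\emph{The limit.} Rescale by $\rho$. Each point of $\bC\cap Z_1$ with $r,s>0$ has a neighbourhood in which the sheet minimises area. Over $\Pi$ this follows from \eqref{eq:order}, \eqref{eq:trap} and Proposition~\ref{prop:dirichlet}(iii). By De Giorgi's theorem the sheet converges smoothly to $\bC$ near these points. Before rescaling it is a normal graph of height $O(\rho^{-1})$, so the quadratic terms in the minimal surface equation are negligible. A subsequence of the functions $(F-h)/e$ on the sheet thus converges to a solution of $\calL f=0$.

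As $e\to\infty$ the term $g_3/e$ disappears, and $f$ satisfies the bound of Lemma~\ref{lem:linear} up to an absolute constant. Let $b$ be as in that lemma, and set $h'=h+eb$. Then $\abs{f-b}\leq C/K$ in $Z_{8/K}$.

In $Z_{8\rho'}$ the centre $h'$ has size $H\leq A\rho'$ at scale $\rho'$, where $A$ is an absolute constant. For sheet $1$ we may even take $H\lesssim\rho^{1/3}$. In both cases we enlarge $H$ so that $H\geq e$. Given any $\Lambda$, we can thus arrange that
\begin{equation}\label{eq:size}
e'(\rho')^{1/2}\geq2\Lambda H^{7/6},
\end{equation}
by taking $\Gamma$ large for sheet $2$, and $\rho$ large for sheet $1$. The constants $\Lambda$ used below depend only on $K$.

\emph{The bound on $S$.} The supersolution given by Lemma~\ref{lem:limit} equals $f$ away from the null set $\{s=0\}$. By the mean-value inequality it is at least $f$ on this set too. Hence $F\geq h'-(C/K)e$ on $S\cap Z_{8\rho'}\cap\{r\geq\delta\rho\}$, for each $\delta>0$ and all late terms. Where $r\leq\delta\rho$ we use \eqref{eq:trap} and $(\rho/r)^{1/2}\leq\delta^{1/4}(\rho/r)^{3/4}$. For small $\delta$ we obtain
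\[
F\geq h'-(C/K)e\,(4\rho'/r)^{3/4}\quad\text{on }S\cap Z_{8\rho'}\cap\{r\leq4\rho'\}.
\]
Apply Corollary~\ref{cor:spine} in translates of $Q_{4\rho'}$, and use \eqref{eq:size}. If $K$ is a large absolute constant, then $(C/K)e$ is much smaller than $e'$. This gives $F\geq h'-e'(\rho'/r)^{1/2}$ on $S\cap Z_{2\rho'}$.

\emph{The bound on $S'$.} Write $g'=g_{\rho',e'}$. On $Z_{3\rho'}$ we have $g'\gtrsim e'$, and there is $N=N(K)$ with $g_{\rho,e}+e\abs b<Ng'$. Fix a smooth, bounded $\chi\geq1$ with $\chi=1$ on $Z_2$ and $\chi=N$ outside $Z_3$. Consider
\[
\Phi_t=-F+h'+(\chi(X/\rho')+t)g',\qquad0\leq t\leq N .
\]
This is positive on $S'\cap\partial Z_{3\rho'}$ for all $t$, and on $S'\cap\overline Z_{3\rho'}$ for $t=N$. Suppose that, as $t$ decreases, a first zero appears at a point $p\in S'\cap Z_{3\rho'}$.

On $\calT$ we have $g'\geq\frac12(e')^{1/4}\rho'$, by \eqref{eq:zone} and \eqref{eq:plateau}. This exceeds $\abs F+\abs{h'}$, because $e'\to\infty$. Hence $p\notin\calT$, and Lemma~\ref{lem:pushed} shows that $\min(r,s)\geq\delta\rho'$ at $p$. In this region the convergence above gives $F-h'\leq(C/K+o(1))e<g'$ on $S'$. This is a contradiction. Therefore $F\leq h'+g'$ on $S'\cap Z_{2\rho'}$.

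For sheet $1$ the new centre defines $a'$. For sheet $2$ let $\zeta'$ be the zero of $h'$ on the vertical axis. The bounds \eqref{eq:increments} follow from $\abs b\leq C$ and $\partial_zh^R(0,z)\geq1/2$ for $\abs z\leq4R$. Finally $Z_{\rho'}(\zeta')\subset Z_{2\rho'}(\zeta)$.
\end{proof}

\subsection{The largest scale}
Given $\abs\tau\leq R^{1/3}$ and a large integer $k$, define data on $\partial D_{2R}$ as follows. Let $\varphi_2$ be the truncation at $\pm k$ of $(4R-x_1)\tan(F_2/4R)$, which we interpret as $\pm\infty$ where $\pm F_2\geq2\pi R$. Let
\[
\varphi_1=\max\{k(F_1-\tau),\ \varphi_2+1-k^2\abs{x_0}\}.
\]
These functions are continuous and even, and $\varphi_1>\varphi_2$ on $\Pi$.

\begin{lem}\label{lem:start}
Let $\Gamma,e_1,R,k$ be large enough, in this order. For all $\abs\tau\leq R^{1/3}$, the pair with these data is trapped at scale $R$ with parameters $(0,\tau)$.
\end{lem}

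\begin{proof}
Let $k\to\infty$, with $\tau=\tau_k$ convergent. Pass to local Hausdorff limits, in $\overline D_{2R}\times\bR$, of the sets $S,S',\calT$ and of the parts of $S,S'$ over $\partial D_{2R}$. We call the latter limits the \emph{boundary parts}. It suffices to prove \eqref{eq:trap} for the limit sets, with strict inequalities. The set $S$ is mean-concave away from its boundary part. The set $S'$ is mean-concave away from its boundary part and $\calT$.

On the boundary part of $S$ we have $F\geq h$. On that of $S'$ we have $F\leq h$, except possibly, for sheet $1$, at points over $\Pi$ with $F_1\leq\tau$ and $F_2\geq-2\pi R$.

We now slide barriers in the infinite cylinder. If a first contact occurs at $z=\pm\infty$, we translate vertically and take limits. The centres then converge to constants, and all the properties that we use persist. We may therefore treat first contacts as attained.

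Let $H$ be the size of $h$ at scale $2R$; take $H=R^{1/3}$ for sheet $1$. Slide $F-h+Mr^{-3/4}$ from large $M$ down to $\Lambda H^{5/4}$. By Lemma~\ref{lem:free}, with $e=0$, it remains positive on $S$. As in Corollary~\ref{cor:spine} we get $F\geq h-\Lambda H^{7/6}r^{-1/2}$, which gives the first inequality in \eqref{eq:trap}.

By Lemma~\ref{lem:contact}, the bound \eqref{eq:zone} with $\rho=R$ now holds on $\calT$ and at the exceptional boundary points. The functions $t-F$ with $t>0$ are barriers by \eqref{eq:cap}. Sliding them shows that $F\leq C(\Gamma)R$ on $S'$. Hence $-F+h+g_{R,e}$ is positive on $S'$ when $e$ is a large multiple of $R$. Decrease $e$ to $e_1$ or $\Gamma R^{2/3}$, according to the sheet. A first zero cannot occur on $\calT$ or at the exceptional points, by \eqref{eq:plateau}. It cannot occur at the other points of the boundary part, as $g_{R,e}>0$. Elsewhere it is excluded by Lemma~\ref{lem:pushed} with $\chi\equiv1$.
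\end{proof}

\subsection{The choice of boundary data}
We fix $K,\Gamma,e_1$, and allow all further constants to depend on them. Let $\rho_*$ be large, $R=K^J\rho_*$ and $\rho_j=K^{-j}R$. Fix $k=k(R)$ as in Lemma~\ref{lem:start}.

\begin{prop}\label{prop:shoot}
For every $J$ there is $\tau$ so that the corresponding pair is trapped at all the scales $\rho_0,\dots,\rho_J$. The parameters $(\zeta_j,a_j)$ satisfy \eqref{eq:increments}, $\zeta_0=0$ and $\abs{a_J}\leq\rho_*^{1/3}$.
\end{prop}

\begin{proof}
Call $(\zeta_i,a_i)_{i\leq j}$, where $j\leq J$, a \emph{chain} for $\tau$ if the following hold. It starts at $(0,\tau)$ and satisfies \eqref{eq:increments}; the pair is trapped at each scale $\rho_i$ with these parameters; and $\abs{a_i}\leq\rho_i^{1/3}$ for $i<j$. Let $I^\pm$ be the set of $\tau\in[-R^{1/3},R^{1/3}]$ that have a chain ending with $\pm a_j\geq\rho_j^{1/3}$. These sets are closed, because the pair depends continuously on $\tau$. By Lemma~\ref{lem:start} they contain $\pm R^{1/3}$ respectively.

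They are also disjoint. To see this, take two chains for the same $\tau$. If $\abs{\zeta_i-\zeta_i'}\leq\rho_i/2$, we can compare the two versions of \eqref{eq:trap} at a point of each sheet where $r$ and $s$ are comparable to $\rho_i$. This gives $\abs{\zeta_i-\zeta_i'}\leq C\rho_i^{2/3}$ and $\abs{a_i-a_i'}\leq C$. For large $\rho_*$ the hypothesis then holds at the next step too, so these bounds hold at every common step. Suppose now, without loss of generality, that $a_j\geq\rho_j^{1/3}$ and $a'_{j'}<0$ with $j'\geq j$. Then $a_j\leq C+C(j'-j)\leq C\log\rho_j$, which is absurd for large $\rho_*$.

By connectedness some $\tau$ belongs to neither set. Proposition~\ref{prop:step} extends its chain to the last scale.
\end{proof}

\section{Growth estimates}\label{sec:growth}

Take the pair given by Proposition~\ref{prop:shoot}, and translate it vertically by $-\zeta_J$. All constants below are independent of $R$. Estimates at a scale $\rho$ are asserted for large $\rho$, and for $R$ large in terms of $\rho$. Lemma~\ref{lem:spread} yields such estimates when it is applied to an arbitrary sequence of scales and pairs.

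We have $\abs{\zeta_j-\zeta_J}\leq C\rho_j^{2/3}$ and $\abs{\zeta_J}\leq CR^{2/3}$. At a scale $\rho\leq R^{3/4}$ the centre of sheet $2$ is therefore $z+O(\rho^{2/3})$. Put
\[
\Psi_\rho=\rho^{3/2}\big(\abs x^{-1}r^{-1/2}+\abs x^{-1/2}s^{-1}\big),
\]
so that $g_{\rho,e}\lesssim e\Psi_\rho$. There are thus numbers $a(\rho)$, with $\abs{a(\rho)}\leq C\log\rho$ and $\abs{a(\rho')-a(\rho)}\leq C$ for $\rho\leq\rho'\leq2\rho$, so that in $Z_\rho$
\begin{align}
F_1&\leq a(\rho)+C(\rho/r)^{1/2}\ \text{ on }E_1^+, &F_1&\geq a(\rho)-C\Psi_\rho\ \text{ on }E_1^-,\label{eq:one}\\
F_2&\geq z-C\rho^{2/3}(\rho/r)^{1/2}\ \text{ on }E_2^-, &F_2&\leq z+C\rho^{2/3}\Psi_\rho\ \text{ on }E_2^+.\label{eq:two}
\end{align}
Corollary~\ref{cor:spine} improves the first of these bounds. On $E_1^+\cap Q_\rho$ it gives
\begin{equation}\label{eq:sharp}
F_1\leq a(\rho)+C+C(\log\rho)^{5/4}r^{-3/4},\qquad\text{and hence}\qquad F_1\leq C\log\rho .
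\end{equation}

\subsection{The force between the sheets}
Let $\rho^{9/10}\leq\sigma\leq\rho$, and let $X_*$ be a point with $s=0$, $\abs y=\abs{y'}=\sigma/8$ and $z=-\rho/4$. The cones $\bC_1$ and $\bC_2$ are tangent at $X_*$.

\begin{lem}\label{lem:force}
There is $c>0$ with the following property. If $\abs\tau\leq\rho^{1/2}$ and $F_1\leq\tau$ on $E_1^+\cap B_{\sigma/16}(X_*)$, then
\[
F_1\leq\tau-c(\rho/\sigma)^{3/2}\quad\text{on }E_1^+\cap B_{c\sigma}(X_*).
\]
Moreover the graph of $u_1$ is not stationary in $B_{\sigma/16}(X_*)$.
\end{lem}

\begin{proof}
Rescale by $\sigma$ and let $\rho\to\infty$. By \eqref{eq:one} and \eqref{eq:two}, each sheet converges smoothly to its cone away from $\{s=0\}$, as in Proposition~\ref{prop:step}. The areas are bounded, and an integral varifold does not charge $\{s=0\}$. Hence the two-valued graph converges to $\abs{\bC_1}+\abs{\bC_2}$.

By Theorem~\ref{thm:known}(c) it is thus a two-valued graph, with Lipschitz constant at most one, over a disc $2D$ in the common tangent plane at $X_*$. Here $D$ has radius comparable to $\sigma$. Each sheet is smooth in $\{x_0>0\}$, and is a single graph away from a thin tube around $\{s=0\}$. So it is the graph of an even Lipschitz function $\psi_i$ on $2D$. Measure heights in the direction $-\nabla q_i(X_*)$, so that $E_i^-$ lies below the graph of $\psi_i$. Then $\psi_1\geq\psi_2$ on $\{x_0=0\}$.

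As $u_1$ is a supersolution, $E_1^-$ minimises perimeter among larger sets, and $\psi_1$ is a supersolution as well. The union of the sheets is stationary. Writing $\mathsf T(p)=p/\sqrt{1+\abs p^2}$, we find a measure $\mu\geq0$ with
\[
-\dv\mathsf T(D\psi_1)=\mu=\dv\mathsf T(D\psi_2).
\]
Let $\bC_i$ be the graph of $k_i$, and put $v_i=\psi_i-k_i$. Then $-\dv(A_1Dv_1)=\mu=\dv(A_2Dv_2)$, with symmetric, uniformly elliptic $A_i$. On the sheet, $-F_i$ equals $\sigma^2v_i$ times a factor that is bounded above and below. Moreover \eqref{eq:order} gives $v_1-v_2\geq-Cs^2/\sigma$ on $\{x_0=0\}$.

Let $p_i\geq0$ be the Green potential of $\mu$ in $D$ for the operator $-\dv(A_iD\,\cdot)$. Then $v_1-p_1$ and $v_2+p_2$ solve the homogeneous equations. The mean of $\Psi_\rho$ over either sheet is at most $C(\rho/\sigma)^{3/2}\leq C\rho^{3/20}$, and $z\leq-\rho/8$ there. By \eqref{eq:one} and \eqref{eq:two}, the means of $(v_1)_+$ and of $(c\rho\sigma^{-2}-v_2)_+$ over $D$ are $o(\rho\sigma^{-2})$. The local boundedness estimate for subsolutions gives
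\[
v_1-p_1\leq o(\rho\sigma^{-2}),\qquad v_2+p_2\geq(c-o(1))\rho\sigma^{-2}\qquad\text{in }\tfrac12D .
\]
Consequently $p_1+p_2\geq c'\rho\sigma^{-2}$ on the set
\[
Y=\tfrac12D\cap\{x_0=0,\ s\leq\beta\},\qquad\beta=c''(\rho/\sigma)^{1/2}.
\]
The Green functions are at most $C\abs{X-X'}^{-7}$, and are bounded below in the same way in the concentric half disc \cite{LSW}. The set $Y$ is comparable to the product of a two-dimensional disc of radius $\beta$ and a six-dimensional disc of radius $\sigma$. So the mean of $\abs{\,\cdot-X'}^{-7}$ over $Y$ is at most $C\beta^{-1}\sigma^{-6}$, for every $X'$. Averaging over $Y$ yields
\[
\mu(D)\geq c\rho\sigma^{-2}\beta\sigma^6\geq c(\rho/\sigma)^{3/2}\sigma^5 .
\]
In particular $\mu\neq0$.

Finally let $\{F_1=\tau\}$ be the graph of $k^\tau$. By \eqref{eq:cap} its mean curvature is $O(\abs\tau^3\sigma^{-10})$. The function $\psi_1-k^\tau$ is non-negative in $2D$. It solves a uniformly elliptic equation whose right-hand side is $\mu$, up to this error. The lower bound for the Green function of $2D$ gives
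\[
\psi_1-k^\tau\geq c\mu(D)\sigma^{-7}-C\abs\tau^3\sigma^{-8}\geq c'(\rho/\sigma)^{3/2}\sigma^{-2}\quad\text{in }D,
\]
which is the desired estimate.
\end{proof}

\subsection{The logarithmic drift}
When $\sigma=\rho$, the gain in Lemma~\ref{lem:force} is independent of the scale. This is the resonance described in the introduction.

\begin{prop}\label{prop:drift}
There are $c,C>0$ so that $a(\rho)\geq c\log\rho-C$.
\end{prop}

\begin{proof}
Let $t(\rho)$ be the supremum of $F_1-\rho^{1/4}r^{-3/4}$ over $E_1^+\cap Q_\rho$. By \eqref{eq:sharp} and the second bound in \eqref{eq:one}, $\abs{t(\rho)-a(\rho)}\leq C$. On $E_1^+\cap Q_\rho$ we have
\[
F_1\leq t(\rho)+\rho^{-1/2}(\rho/r)^{3/4}.
\]
Lemma~\ref{lem:force}, with $\sigma=\rho$ and $\tau=t(\rho)+C\rho^{-1/2}$, gives $F_1\leq t(\rho)-c$ on $E_1^+\cap B_{c\rho}(X_*)$. Now apply Lemma~\ref{lem:spread} to $E_1^+$ and $-F_1$. We obtain
\[
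F_1\leq t(\rho)-c'+C(\log\rho)^{5/4}r^{-3/4}\quad\text{on }E_1^+\cap Q_{\rho/4}.
\]
Thus $t(\rho/4)\leq t(\rho)-c'$ for all large $\rho$, and the claim follows by iteration.
\end{proof}

\subsection{Local bounds}
It remains to show that neither sheet escapes to infinity as $R\to\infty$.

\begin{prop}\label{prop:bounds}
For $x$ in any given disc and all large $R$,
\begin{gather*}
-C(1+\abs x)^{20}\leq u_1(x)\leq\exp\big(C(1+\abs x^3)\big),\\
-C(1+\abs x)^{60}\leq u_2(x)\leq C(1+\abs x)^3 .
\end{gather*}
\end{prop}

\begin{proof}
Each bound comes from the last conclusion of Lemma~\ref{lem:spread}, applied in a cylinder centred on the vertical axis.

\emph{The upper bound for $u_2$.} Centre $Q_\rho$ at height $2\rho$. There \eqref{eq:two} gives $F_2\geq\rho-C\rho^{2/3}(\rho/r)^{1/2}$ on $E_2^-$. The lemma applies with $T=\rho/2$, and shows that $u_2<2\rho$ where $\abs x\leq c\rho^{1/3}$.

\emph{The lower bound for $u_1$.} Let $\sigma=\rho^{9/10}$, and centre $Q_\sigma$ at height $-\rho/4$. There $-F_1\geq-C\log\rho$ on $E_1^+$, by \eqref{eq:sharp}. By Lemma~\ref{lem:force}, $-F_1\geq c\rho^{3/20}$ on $E_1^+\cap B_{c\sigma}(X_*)$. Hence $u_1>-\rho/4$ where $\abs x\leq c\rho^{1/20}$.

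\emph{The remaining bounds.} We treat these together, with the following notation:
\[
\begin{array}{ccccc}
S&F&\zeta&T_\sigma&e_\sigma\\\hline
E_1^-&F_1&C\rho^3&a(\sigma)&1\\
E_2^+&-F_2&-C\rho^{20}&\sigma&\sigma^{2/3}
\end{array}
\]
In both cases $e_\sigma=o(T_\sigma)$ as $\sigma\to\infty$; in the first this is Proposition~\ref{prop:drift}. By the two bounds just proved and Proposition~\ref{prop:dirichlet}(iii), we can choose $C$ so that $S$ minimises perimeter in $Z_{8\rho}(\zeta)$.

Let $\sigma\leq2\rho$ be large. The set $E_1^-$ is preserved by downward translations, and $E_2^+$ by upward translations. We may thus use \eqref{eq:one} at height $0$, or \eqref{eq:two} at height $-2\sigma$. We find that on $S\cap Z_{8\rho}(\zeta)\cap\{\sigma/4\leq\abs x\leq2\sigma\}$,
\[
F\geq T_\sigma-Ce_\sigma\big((\sigma/r)^{1/2}+\sigma/s\big).
\]
We claim that the term $\sigma/s$ may be dropped where $\sigma/2\leq\abs x\leq\sigma$ and $\abs{z-\zeta}\leq\rho$. It suffices to consider a point $p\in S$ there with $s\leq\sigma/100$ and $F(p)<T_\sigma$.

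Rescale by $\sigma$ and let $\sigma\to\infty$. Any limit of $S$ is a perimeter minimiser that lies in $\{F\geq0\}$. By the density estimates it touches $\bC$ at the limit of $p$. By the strong maximum principle and De Giorgi's theorem, $\partial S$ is therefore a graph of small slope over $\bC$ in $B_{\sigma/20}(p)$. Its height relative to $\{F=T_\sigma\}$ solves a uniformly elliptic equation, with right-hand side $O(\sigma^{-7})$. The negative part of this height has mean $O(e_\sigma\sigma^{-2})$, as $\sigma/s$ is integrable. The local boundedness estimate gives $F(p)\geq T_\sigma-Ce_\sigma$, as claimed.

Now combine these estimates over all $\sigma$, using that $T_\sigma\geq0$ for large $\sigma$ and that $F$ is bounded where $\abs x$ is bounded. In the translate of $Q_\rho$ centred at height $\zeta$ we get $F\geq-Ce_\rho(\rho/r)^{1/2}$ on $S$. Moreover $F\geq T_\rho/2$ on $S$ in a ball of radius $c\rho$ centred on $\bC$. By Lemma~\ref{lem:spread}, $S$ misses the ball of radius $cT_\rho^{1/3}$ around $(0,\zeta)$. In other words $u_1<C\rho^3$ where $\abs x\leq c(\log\rho)^{1/3}$, and $u_2>-C\rho^{20}$ where $\abs x\leq c\rho^{1/3}$.
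\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It suffices to take $n=9$, as we may then add redundant variables. By Proposition~\ref{prop:bounds} and the gradient estimate, a subsequence of the pairs converges locally uniformly as $R\to\infty$. The limits $u_1,u_2$ are locally Lipschitz on $\bR^9$, and the graph of $u=\{u_1,u_2\}$ is stationary. By Theorem~\ref{thm:known}(b), $u\in C^{1,1/2}_{\mathrm{loc}}(\bR^9;\calA_2)$.

The upper bound for its growth is in Proposition~\ref{prop:bounds}. For the lower bound take $x=(0,0,0,y,0)$, so that $F_1(x)=\abs x^3$. Let $\rho=\exp(\abs x^3/2C)$, with $C$ as in \eqref{eq:sharp}. When $\abs x$ is large we have $(x,\rho)\in Q_\rho$ and $F_1(x)>C\log\rho$. Hence $(x,\rho)\notin E_1^+$ for the approximating pairs, and
\begin{equation}\label{eq:exp}
u_1(x)\geq\exp(\abs x^3/2C).
\end{equation}
The bounds \eqref{eq:one} and \eqref{eq:two} pass to the limit. As at the start of the proof of Lemma~\ref{lem:force}, they show that the blowdown cone is $\abs{\bC_1}+\abs{\bC_2}$.

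Finally suppose that $u$ has no branch points. As $\bR^9$ is simply connected, $u$ then consists of two entire analytic solutions. One of them, say $f$, equals $u_1$ in $\{x_0>0\}$. By \eqref{eq:exp} and the polynomial bound for $u_2$, there is a non-empty open subset of $\Pi$ on which $u_1>u_2$. There $u_1$ is smooth and even, so $\partial f/\partial x_0=0$. By analyticity this holds on all of $\Pi$, and $u_1$ solves the minimal surface equation on $\bR^9$. But for a fixed large $\rho$, the lower bound for $\mu(D)$ in Lemma~\ref{lem:force} is independent of $R$. It passes to the limit, because the functions $\psi_1$ are uniformly Lipschitz and converge smoothly away from $\{x_0=0\}$. So the graph of $u_1$ is not stationary. This contradiction completes the proof. \qed

\end{document}
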